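# Stein discrepancy controls total variation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the real line, Stein's method bounds the total variation distance to the Gaussian law by the Stein discrepancy. We prove this bound in every dimension, with an absolute constant and without any regularity assumption. It holds for the stronger Hellinger distance, and for every target with a Lipschitz score and a Poincaré inequality, with optimal dependence on the target. The classical $L^1$ form of the bound fails in every dimension $d\ge2$, by exactly one logarithm. Consequences include a multivariate fourth moment theorem in total variation that is uniform in the dimension and the chaos orders, and the rate $d/n$ in the entropic central limit theorem without log-concavity.

## 1. Introduction

Throughout, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm and $\gamma$ is the standard Gaussian measure on $\mathbb R^d$. The constants $C,c>0$, and those implicit in $\lesssim$, are absolute. We write
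$$d_{TV}(\nu,\mu)=\tfrac12\int|d\nu-d\mu|,\qquad d_H(\nu,\mu)^2=\int\big(\sqrt{d\nu}-\sqrt{d\mu}\big)^2,$$
so that $d_{TV}\le d_H$. Random vectors are identified with their laws, and $D(X)$ is the relative entropy of $X$ with respect to $\gamma$.

### 1.1 The problem and previous results

A matrix field $\tau$ is a *Stein kernel* for a random vector $X$ if
$$\mathbb E\langle X,v(X)\rangle=\mathbb E\langle\tau(X),\nabla v(X)\rangle\qquad\text{for all }v\in C_c^\infty(\mathbb R^d;\mathbb R^d),$$
where $(\nabla v)_{ij}=\partial_jv_i$. Its *discrepancy* is $S=(\mathbb E|\tau(X)-I|^2)^{1/2}$. For $d=1$, a basic inequality of Stein's method [S, CPU, NP] is
$$d_{TV}(X,\gamma)\le 2\,\mathbb E|\tau(X)-1|\le 2S.\tag{1}$$
It holds because the Stein equation with bounded right-hand side has a Lipschitz solution. For $d\ge2$ this is false, already for the equation $\operatorname{div}v=h$ [Mc]. The multivariate theory has therefore used weaker distances or additional assumptions.

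* The discrepancy controls the Wasserstein distances $W_1$ [NPR] and $W_2$ [LNP]. On Wiener space it also controls the distance over convex sets, with a dimension-dependent constant [NPY].
* The HSI inequality of Ledoux, Nourdin and Peccati [LNP] states that $D(X)\le\frac12S^2\log(1+\mathcal I/S^2)$, where $\mathcal I$ is the relative Fisher information. It gives total variation only when $\mathcal I<\infty$, and with a logarithmic loss.
* For vectors of multiple Wiener integrals, Nourdin, Peccati and Swan [NPS] obtained an entropic fourth moment bound with a logarithmic loss. Herry, Malicet and Poly [HMP] proved smooth convergence of the densities. Both works fix the dimension and the chaos orders.
* Mijoule, Reinert and Swan [MRS] developed Stein operators and kernels for general multivariate densities. For targets with a Poincaré inequality, their Stein factors concern Lipschitz test functions and lead to Wasserstein bounds.

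To my knowledge, $d_{TV}(X,\gamma)\le C_dS$ was not known for any $d\ge2$.

### 1.2 Main results

Let $\mu=e^{-V}dx$ be a probability measure on $\mathbb R^d$ such that
$$\nabla V\text{ is }\kappa\text{-Lipschitz},\qquad \operatorname{Var}_\mu g\le C_P\int|\nabla g|^2d\mu\quad\text{for all smooth }g.$$
Convexity of $V$ is not assumed. Put $K=\kappa C_P$; for $\mu=\gamma$ we have $K=1$. The Stein operators of $\mu$ are
$$\delta v=\langle\nabla V,v\rangle-\operatorname{div}v,\qquad Lu=-\delta\nabla u=\Delta u-\langle\nabla V,\nabla u\rangle .$$
Up to sign, $\delta$ is the canonical divergence operator of [MRS].

Let $\nu$ be any probability measure on $\mathbb R^d$. A matrix field $\eta$ and a vector field $b$, both in $L^1(\nu)$, form a *Stein pair* for $\nu$ if
$$\int\delta v\,d\nu=\int\big(\langle\eta,\nabla v\rangle+\langle b,v\rangle\big)\,d\nu\qquad\text{for all }v\in C_c^\infty(\mathbb R^d;\mathbb R^d).\tag{2}$$
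They form a *weak Stein pair* if (2) holds for all $v=\nabla u$ with $u\in C_c^\infty(\mathbb R^d)$. Set
$$S_p=\big\|(|\eta|^2+|b|^2/\kappa)^{1/2}\big\|_{L^p(\nu)} .$$

**Theorem 1.** *For every weak Stein pair,*
$$d_{TV}(\nu,\mu)\le d_H(\nu,\mu)\le C\sqrt K\,S_2 .$$
*In particular, every random vector with a Stein kernel $\tau$ satisfies*
$$d_{TV}(X,\gamma)\le d_H(X,\gamma)\le C\,\big(\mathbb E|\tau(X)-I|^2\big)^{1/2}.\tag{3}$$

The measure $\nu$ need not have a density, and $\tau$ need not be symmetric, positive or continuous. By the Riesz representation theorem, Theorem 1 is equivalent to
$$d_H(\nu,\mu)\le C\sqrt K\,\sup\Big\{\int Lu\,d\nu:\ u\in C_c^\infty,\ \int\big(|\nabla^2u|^2+\kappa|\nabla u|^2\big)d\nu\le1\Big\}.$$

**Theorem 2.** *Let $1\le p\le2$ and $0<\varepsilon\le1$. If $\nu$ has a Stein pair with $KS_p\le\varepsilon$, then*
$$d_{TV}(\nu,\mu)\le C\varepsilon\,\min\Big\{\frac1{p-1},\ \log\frac e\varepsilon\Big\}.$$

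**Theorem 3 (sharpness).**

*(a) For every target $\mu$ as above, with $C_P$ its optimal Poincaré constant, the best constant in Theorem 1 is at least $\sqrt K/2$.*

*(b) In every dimension $d\ge2$ there are random vectors with Stein kernels for which $\varepsilon=\mathbb E|\tau(X)-I|>0$ is arbitrarily small and $d_{TV}(X,\gamma)\ge c\,\varepsilon\log(1/\varepsilon)$.*

Thus the outer inequality in (1) extends to all dimensions, up to an absolute constant, while the first one loses exactly a logarithm. Applications are in Section 6.

### 1.3 Idea of the proof

Along the Langevin flow, the Fisher information at time $t$ is at most $CS^2/t$, as in [LNP]. This bound is not integrable at $0$. We use a second piece of information: the Stein pair also dissipates along the flow, so its squared gradient is integrable in time.

Where the pair is small, Bochner's identity bounds the gradient of the density by the gradient of the pair, with no dimensional loss. The remaining region has small mass. We join the two regions with a bounded auxiliary function of the density and the pair, in the spirit of Burkholder's method.

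The regularizing effect of a divergence constraint is known in qualitative form in geometric measure theory [A, DR]. The proof of Theorem 2 passes through a dimension-free weak-type estimate. For Riesz transforms, such an estimate was recently obtained by a different method in [OSS].

## 2. The flow of a Stein pair

### 2.1 Preliminaries

By rescaling we assume $\kappa=1$, so that $K=C_P$. We may also assume that $V$ is smooth, with bounded derivatives of every order $\ge2$. Indeed, convolution with an even mollifier of radius $\epsilon$ preserves the Lipschitz bound and changes $V$ and $\nabla V$ uniformly by at most $\epsilon^2$ and $\epsilon$. The change in $\nabla V$ can be added to $b$. The normalized target and its Poincaré constant converge as $\epsilon\to0$.

Write $H=\nabla^2V$, so that $\|H\|_{op}\le1$. We apply $L$ entrywise, and apply $\delta$ to matrices row by row. Then $\delta$ is the formal adjoint of $\nabla$ in $L^2(\mu)$, and
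$$\nabla L=(L-H)\nabla,\qquad \delta(L-H)=L\delta .\tag{4}$$
For $v\in C_c^\infty$, integration by parts gives Bochner's identity
$$\int(\delta v)^2d\mu=\int\Big(\sum_{i,j}\partial_iv_j\,\partial_jv_i+\langle Hv,v\rangle\Big)d\mu\le\int\big(|\nabla v|^2+|v|^2\big)d\mu.\tag{5}$$
Summing over rows gives the same inequality for matrix fields.

Fix radial cutoffs $\chi_n=\chi(\cdot/n)\in C_c^\infty$ with $0\le\chi_n\uparrow1$ and $|\nabla\chi_n|\lesssim1/n$, where $\chi=1$ near $0$. Since $\nabla V$ grows at most linearly, the functions $L\chi_n$ are uniformly bounded and tend to $0$ pointwise. Their bound will be used only for dominated convergence.

Note that $K\ge1$. Indeed, by (5) and the Poincaré inequality,
$$\int\chi_n\,d\mu=\operatorname{Cov}_\mu\big(x_1,\delta(\chi_ne_1)\big)\le\sqrt K\,(1+o(1)).$$

Let $X_t^x$ solve $dX_t=-\nabla V(X_t)dt+\sqrt2\,dW_t$ with $X_0=x$. Its Jacobian $J_t=\nabla_xX_t^x$ solves $\dot J_t=-H(X_t)J_t$. Put
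$$P_tg(x)=\mathbb E\,g(X_t^x),\qquad Q_tw(x)=\mathbb E\big[J_t^{\mathsf T}w(X_t^x)\big],$$
with $Q_t$ acting on matrices row by row. The spatial derivatives of the flow are bounded on bounded time intervals, so both semigroups preserve $C_b^\infty$. The measure $\mu$ is invariant for $P_t$.

For $g,w\in C_c^\infty$ we have the standard identities
$$\partial_tQ_tw=(L-H)Q_tw=Q_t(L-H)w,\qquad\nabla P_tg=Q_t\nabla g,\qquad\delta Q_tw=P_t\delta w.\tag{6}$$
The last follows from (4), because both sides solve $\partial_tu=Lu$ with the same initial value and at most linear growth.

Write $N_tw=(P_t|w|^2)^{1/2}$. For $0<t\le1$,
$$|Q_tw|\lesssim N_tw,\qquad|\nabla P_tw|\lesssim t^{-1/2}N_tw,\qquad|\nabla(Q_t-P_t)w|\lesssim N_tw.\tag{7}$$
The first bound follows from $\|J_t\|_{op}\le e^t$. The second is the reverse Poincaré inequality [BGL], summed over components:
$$P_t(g^2)\ge2\int_0^tP_u|\nabla P_{t-u}g|^2du\ge(1-e^{-2t})|\nabla P_tg|^2 .$$
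The third follows from the first two and Duhamel's formula $(Q_t-P_t)w=-\int_0^tP_{t-u}(HQ_uw)\,du$.

### 2.2 The evolving fields

Let $(\eta,b)$ be a weak Stein pair with $S_p<\infty$, where $1\le p\le2$. We run the flow from the midpoint $\bar\nu=(\nu+\mu)/2$. For $t>0$, define a scalar field $f_t$, a matrix field $F_t$ and a vector field $A_t$ by their action on test functions:
$$\begin{aligned}
\int gf_t\,d\mu&=\int P_tg\,d\bar\nu,\\
\int\langle G,F_t\rangle\,d\mu&=\tfrac12\int\langle\eta,Q_tG\rangle\,d\nu,\\
\int\langle w,A_t\rangle\,d\mu&=\tfrac12\int\big(\langle\eta,\nabla Q_tw\rangle+\langle b,Q_tw\rangle\big)\,d\nu .
\end{aligned}$$
Put $B=A-\delta F$. The operators $L$ and $L-H$ are formally symmetric in $L^2(\mu)$. Hence (6) and (4) give, in the sense of distributions,
$$\partial_tf=Lf,\quad\partial_tF=LF-FH,\quad\partial_tA=LA-HA,\quad\partial_tB=LB-HA.\tag{8}$$
By interior parabolic regularity, all these fields are smooth on $(0,\infty)\times\mathbb R^d$.

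Let $\nu_t=f_t\mu=(\nu P_t+\mu)/2$, and let $E_t$ denote integration against $\nu_t$, with all fields evaluated at time $t$. Since $f\ge1/2$, we may define
$$r=\frac1f\in(0,2],\qquad s=\nabla\log f,\qquad\alpha=\frac Af,\qquad Y=(M,\beta)=\Big(\frac Ff,\frac Bf\Big).$$
If $q_0,q$ are the densities of $\mu$ and $\nu P_t$, then $r-1=(q_0-q)/(q_0+q)$. Therefore
$$d_{TV}(\nu P_t,\mu)=E_t|r-1|,\qquad d_H(\nu P_t,\mu)^2\le2E_t(r-1)^2.\tag{9}$$

**Lemma 4.** *For $0<t\le1$,*
$$\|Y\|_{L^p(\nu_t)}\lesssim S_p,\qquad\|\alpha\|_{L^p(\nu_t)}\lesssim t^{-1/2}S_p .$$

*Proof.* Since $Q_t\nabla w=\nabla P_tw$,
$$\int\langle w,B_t\rangle\,d\mu=\tfrac12\int\big(\langle\eta,\nabla(Q_t-P_t)w\rangle+\langle b,Q_tw\rangle\big)\,d\nu.$$
The conjugate exponent $p'$ is at least $2$, so Jensen's inequality gives $\|N_tw\|_{L^{p'}(\bar\nu)}\le\|w\|_{L^{p'}(\nu_t)}$. By (7), Hölder's inequality and $\nu/2\le\bar\nu$,
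$$|E_t\langle w,\beta\rangle|\lesssim S_p\|w\|_{L^{p'}(\nu_t)}.$$
Duality gives the bound on $\beta$. The same argument applies to the definitions of $F_t$ and $A_t$, with an additional factor $t^{-1/2}$ for $A_t$. ∎

**Lemma 5.** *For a Stein pair, $s=\alpha$. For a weak Stein pair, $\xi\in C_c^\infty(\mathbb R^d)$ and $0<\sigma\le1$,*
$$\|\xi s\|\le\|\xi\alpha\|+\frac2\sigma\|\nabla\xi\|,\qquad\text{with norms in }L^2(f_t^{1-\sigma}\mu).\tag{10}$$
*Consequently $E_t|s|^2\le E_t|\alpha|^2$.*

*Proof.* For a Stein pair and $w\in C_c^\infty$, identity (2) extends to $v=Q_tw$. To see this, apply it to $\chi_nv$ and use dominated convergence, noting that $v$, $\nabla v$ and $\delta v=P_t\delta w$ are bounded. For a weak pair the same holds when $w=\nabla u$ with $u\in C_c^\infty$, by applying (2) to $\nabla(\chi_nP_tu)$. In either case, since $\int\delta w\,d\mu=0$,
$$\int\langle w,A_t\rangle\,d\mu=\tfrac12\int P_t\delta w\,d\nu=\int(\delta w)f_t\,d\mu=\int\langle w,\nabla f_t\rangle\,d\mu .$$
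This proves the first claim.

For a weak pair, take $u=\xi^2f_t^{-\sigma}$. The last identity then says that $\xi s-\frac2\sigma\nabla\xi$ is orthogonal to $\xi s-\xi\alpha$ in $L^2(f_t^{1-\sigma}\mu)$. In a Hilbert space, $\langle x-y,x-z\rangle=0$ implies $\|x-\frac{y+z}2\|=\|\frac{y-z}2\|$, and hence $\|x\|\le\|y\|+\|z\|$. This proves (10).

Taking $\xi=\chi_n$ and letting $n\to\infty$ gives $E_t[f^{-\sigma}|s|^2]\le2^\sigma E_t|\alpha|^2$. Let $\sigma\to0$ and apply Fatou's lemma. ∎

## 3. The key estimate

**Proposition 6.** *Suppose either that $(\eta,b)$ is a Stein pair and $0<\lambda\le1$, or that it is a weak Stein pair and $\lambda=1$. Then for all $0<t_0<1$ and $1\le p\le2$,*
$$E_{t_0}\big[(r-1)^2\wedge\lambda^2\big]\lesssim E_1\big[(r-1)^2\wedge\lambda^2\big]+\lambda^{2-p}S_p^p .$$

*Proof.* Let $\mathcal D=\partial_t-L-2\langle s,\nabla\rangle$, so that $(\partial_t-L)(fU)=f\,\mathcal DU$ for smooth $U$. By (8),
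$$\mathcal Dr=0,\qquad\mathcal DY=R:=(-MH,\,-H\alpha),\qquad|R|\le|Y|+|\alpha| .$$
For a smooth function $\Psi(r,y)$, the chain rule gives
$$\mathcal D\big[\Psi(r,Y)\big]=\langle\nabla_y\Psi,R\rangle-\sum_{k=1}^d\nabla^2\Psi\big[\partial_k(r,Y),\partial_k(r,Y)\big].\tag{11}$$
If $U$ is smooth and $E_t|U|$ is bounded on $[t_0,1]$, then
$$E_1[\chi_nU]-E_{t_0}[\chi_nU]=\int_{t_0}^1E_t[\chi_n\,\mathcal DU]\,dt+o(1)\qquad(n\to\infty).\tag{12}$$
The error term is $\int_{t_0}^1E_t[U\,L\chi_n]\,dt$, which tends to $0$ by dominated convergence.

Put $m=|Y|\wedge\lambda$ and $\Lambda=\lambda^{2-p}S_p^p$. Since $m\le\lambda^{2-p}|Y|^{p-1}$, Lemma 4 and Hölder's inequality give
$$\sup_{0<t\le1}E_t\big[m|Y|\big]\lesssim\Lambda,\qquad\int_0^1E_t\big[m|R|\big]\,dt\lesssim\Lambda\int_0^1\frac{dt}{\sqrt t}\lesssim\Lambda.\tag{13}$$

**Step 1: the pair dissipates.** Define
$$\Gamma=\mathbf 1_{\{|Y|\le\lambda/2\}}\big(|\nabla Y|^2+|Y|^2\big),\qquad \rho(y)=\lambda\sqrt{\lambda^2+|y|^2}-\lambda^2 .$$
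Then $0\le\rho(Y)\le m|Y|$ and $|\nabla\rho(Y)|\le m$. Moreover
$$\nabla^2\rho(y)\succeq\lambda^3(\lambda^2+|y|^2)^{-3/2}\,\mathrm{Id}\succeq\tfrac12\mathbf 1_{\{|y|\le\lambda/2\}}\,\mathrm{Id}.$$
Apply (11) and (12) to $U=\rho(Y)$. By Fatou's lemma,
$$\frac12\int_{t_0}^1E_t\big[\mathbf 1_{\{|Y|\le\lambda/2\}}|\nabla Y|^2\big]dt\le E_{t_0}\rho(Y)+\int_{t_0}^1E_t\big[m|R|\big]dt .$$
Since $|Y|^2=m|Y|$ on $\{|Y|\le\lambda/2\}$, (13) yields
$$\int_{t_0}^1E_t\Gamma\,dt\lesssim\Lambda.\tag{14}$$

**Step 2: where the pair is small, it controls the score.** Fix a smooth function $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\zeta=\theta(|Y|/\lambda)$. We claim that for each $t$,
$$E_t\big[\zeta^2|\nabla r|^2\big]\lesssim E_t\Gamma.\tag{15}$$

Let $\xi=\zeta\chi_n$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. Dividing $A=\delta(fM)+B$ by $f$ gives $\alpha=\delta M-Ms+\beta$. Hence
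$$\xi\alpha=\delta(\xi M)+M\nabla\xi+\xi\beta-\xi Ms.\tag{16}$$
On the support of $\xi$ we have $|Y|\le\lambda/2\le1/2$. Also $|\nabla\zeta|\lesssim\sqrt\Gamma/\lambda$. Therefore, pointwise,
$$|\nabla(\xi M)|+|\xi M|+|M\nabla\xi|+|\xi\beta|\lesssim\sqrt\Gamma+1/n,\qquad|\xi Ms|\le\tfrac12|\xi s| .$$
Apply (5) to $\xi M$. Then (16) gives
$$\|\xi\alpha\|\le\tfrac12\|\xi s\|+C\big(\|\sqrt\Gamma\|+1/n\big).$$
A pointwise bound on the divergence would have cost a factor $\sqrt d$ here.

For a Stein pair, $\alpha=s$. For a weak pair and $\lambda=1$, inequality (10) with $\sigma=1$ gives $\|\xi s\|\le\|\xi\alpha\|+C(\|\sqrt\Gamma\|+1/n)$. In both cases
$$\|\xi s\|\le\tfrac12\|\xi s\|+C\big(\|\sqrt\Gamma\|+1/n\big).$$
The norm $\|\xi s\|$ is finite because $\xi$ has compact support. Absorbing it and letting $n\to\infty$ gives $\|\zeta s\|\lesssim\|\sqrt\Gamma\|$. Finally, $\nabla r=-rs$ and $\mu=r\nu_t\le2\nu_t$, so
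$$E_t\big[\zeta^2|\nabla r|^2\big]=\int r\zeta^2|s|^2d\mu\le2\|\zeta s\|^2\lesssim\int\Gamma\,d\mu\le2E_t\Gamma .$$
This proves (15).

**Step 3: the auxiliary function.** Let $\Phi(u)=u^2/(1+u^2)$ and
$$\Psi(r,y)=\lambda^2\,\Phi\Big(\frac{r-1}\lambda\Big)\,\theta\Big(\frac{|y|}\lambda\Big)^2 .$$
The functions $\Phi,\Phi',\Phi''$ are bounded. The gradient of $y\mapsto\theta(|y|)$ and the operator norm of its Hessian are bounded by absolute constants, and both vanish outside $\{\frac14\le|y|\le\frac12\}$. Thus, at the point $(r,Y)$,
$$|\nabla_y\Psi|\lesssim m,\qquad|\partial_r^2\Psi|\lesssim\zeta^2,\qquad|\partial_r\nabla_y\Psi|\lesssim\zeta,\qquad\|\nabla_y^2\Psi\|_{op}\lesssim\mathbf 1_{\{|Y|\le\lambda/2\}} .$$
By (11) and the Cauchy–Schwarz inequality,
$$\big|\mathcal D[\Psi(r,Y)]\big|\lesssim m|R|+\zeta^2|\nabla r|^2+\Gamma .$$
Now (12)–(15) give $E_{t_0}\Psi(r,Y)\le E_1\Psi(r,Y)+C\Lambda$. Since $\zeta=1$ when $|Y|\le\lambda/4$,
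$$\Psi(r,Y)\le(r-1)^2\wedge\lambda^2\le2\Psi(r,Y)+16m^2 .$$
By (13), $E_{t_0}m^2\lesssim\Lambda$, and the proposition follows. ∎

## 4. Proofs of Theorems 1 and 2

It remains to estimate $r-1$ at time $1$. Put $g=f_1^{1/p}$, and take norms in $L^p(\mu)$. Since $\|g\|_p=1$, we have $\|g-1\|_p\le2\|g-a\|_p$ for every constant $a\ge0$. The map $x\mapsto x-x^{1-p}$ is $3$-Lipschitz on $[2^{-1/p},\infty)$ and vanishes at $1$. Hence
$$(E_1|r-1|^p)^{1/p}=\|g-g^{1-p}\|_p\le6\|g-a\|_p,\qquad\|\nabla g\|_p=\tfrac1p(E_1|s|^p)^{1/p}.\tag{17}$$

*Proof of Theorem 1.* Take $p=2$ and $a=\int g\,d\mu$. By (17), the Poincaré inequality and Lemmas 5 and 4,
$$E_1(r-1)^2\lesssim K\,E_1|s|^2\le K\,E_1|\alpha|^2\lesssim KS_2^2 .$$
Since $|r-1|\le1$ and $K\ge1$, Proposition 6 with $\lambda=1$ and (9) give $d_H(\nu P_t,\mu)^2\lesssim KS_2^2$ for all $t\in(0,1)$. As $t\to0$, $\nu P_t\to\nu$ weakly. The Hellinger distance is lower semicontinuous under weak convergence, which proves the theorem. For (3), take $\eta=\tau-I$ and $b=0$. ∎

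*Proof of Theorem 2.* We use the Buser–Ledoux inequality [L, DM]: if $\nabla^2V\succeq-I$ and $\mu$ has Poincaré constant $K\ge1$, then $\int|u|\,d\mu\lesssim K\int|\nabla u|\,d\mu$ for every locally Lipschitz $u$ with median $0$.

Apply it to $u=|g-a|^{p-1}(g-a)$, where $a$ is a median of $g$. Hölder's inequality gives $\|g-a\|_p\lesssim K\|\nabla g\|_p$. Since $s=\alpha$, Lemma 4 and (17) give $E_1|r-1|^p\lesssim\varepsilon^p$.

We have $(r-1)^2\wedge\lambda^2\le\lambda^{2-p}|r-1|^p$. Proposition 6 and Markov's inequality therefore give the weak-type bound
$$\nu_t\big(|r-1|\ge\lambda\big)\lesssim(\varepsilon/\lambda)^p\qquad(0<t<1,\ 0<\lambda\le1).$$
By (9) and $|r-1|\le1$,
$$d_{TV}(\nu P_t,\mu)\lesssim\varepsilon+\int_\varepsilon^1(\varepsilon/\lambda)^p\,d\lambda\le\varepsilon+\varepsilon\min\Big\{\frac1{p-1},\log\frac1\varepsilon\Big\}.$$
Let $t\to0$ and use lower semicontinuity. ∎

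**Remark 7.** For $p=1$, the proof uses only that $(\eta\nu,\,b\nu/\sqrt\kappa)$ is a vector measure of total variation $S_1$. It applies unchanged to any finite vector measure representing the left side of (2).

## 5. Proof of Theorem 3

**(a)** Let $g$ be smooth, constant outside a compact set, and of $\mu$-mean zero. For small $t$, the measure $\nu=(1+tg)\mu$ has the Stein pair $\eta=0$, $b=\nabla\log(1+tg)$. As $t\to0$,
$$d_H(\nu,\mu)^2\sim\frac{t^2}4\operatorname{Var}_\mu g,\qquad S_2^2\sim\frac{t^2}\kappa\int|\nabla g|^2d\mu .$$
Optimizing over $g$ proves (a).

**(b)** It suffices to treat $d=2$, since independent Gaussian coordinates can be appended. We use a staircase laminate, following Conti, Faraco and Maggi [CFM].

Identify diagonal $2\times2$ matrices with points $(z_1,z_2)$. A *split* replaces an atom of a measure by two atoms, with the same total mass and barycentre, that differ in only one coordinate. Let $\pi$ be obtained from the unit mass at $0$ by finitely many splits inside $[-\ell,\ell]^2$, and let $\Omega=(0,1)^2$. Then there are $\phi_j\in C_c^\infty(\Omega)$ such that:

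* $\phi_j\to0$ in $C^1$;
* the entries of $\nabla^2\phi_j$ are bounded by $\ell+o(1)$;
* the law of $\nabla^2\phi_j$ under Lebesgue measure on $\Omega$ converges to $\pi$.

This follows by induction on the splits. Suppose the Hessian is close to a given atom on an open set $O$ of nearly the correct measure. To split in coordinate $i$, add $N^{-2}\vartheta(x)w(Nx_i)$. Here $\vartheta\in C_c^\infty(O;[0,1])$ equals $1$ on most of $O$. The function $w$ is periodic, and $w''$ is a slight mollification of the mean-zero step function that takes the two increments in the prescribed proportions. The Hessian changes by $\vartheta\,w''(Nx_i)\,e_i\otimes e_i+O(1/N)$, so a large $N$ completes the step.

Take $\ell=1/100$ and $\varepsilon=2^{-n}\ell$. First split $0$ into the four points $(\pm\varepsilon,\pm\varepsilon)$. Then, for $k=0,\dots,n-1$, treat each atom $(z,-z)$ with $|z|=2^k\varepsilon$ as follows. Split it into $(-z,-z)$ and $(2z,-z)$ in proportions $\frac13,\frac23$. Split the latter into $(2z,2z)$ and $(2z,-2z)$ in proportions $\frac14,\frac34$.

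Stage $k$ acts on total mass $2^{-k-1}$. The mass that it leaves on the line $z_1=z_2$ contributes $\varepsilon/3$ to $\int|z_1|\,d\pi$. At the end, the mass off this line is $2^{-n-1}$, located at $\pm(\ell,-\ell)$. Thus
$$\int|z_1|\,d\pi\ge\frac{n\varepsilon}3,\qquad\int|z_1-z_2|\,d\pi=\varepsilon .$$

Let $q_0$ be the standard Gaussian density, so that $q_0>1/20$ on $\Omega$. For $\phi=\phi_j$ with $j$ large, $q=q_0+\partial_{11}\phi$ is a positive probability density. Define $\tau$ by
$$q\tau=q_0I+\begin{pmatrix}\partial_{22}\phi&-\partial_{12}\phi\\-\partial_{12}\phi&\partial_{11}\phi\end{pmatrix}-(x\,\partial_1\phi-\phi\,e_1)\otimes e_1 .$$
The rows of the middle matrix are divergence-free. Hence $\operatorname{div}(q\tau)=-xq_0-x\,\partial_{11}\phi=-xq$, so $\tau$ is a Stein kernel for $q$. As $j\to\infty$,
$$\int|\tau-I|\,q\,dx\to\int|z_1-z_2|\,d\pi=\varepsilon,\qquad d_{TV}(q,\gamma)=\tfrac12\int|\partial_{11}\phi_j|\,dx\to\tfrac12\int|z_1|\,d\pi\ge\frac{n\varepsilon}6 .$$
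Since $n\ge c\log(1/\varepsilon)$, this proves (b). ∎

## 6. Applications

### 6.1 Stein factors for bounded test functions

The Stein equation $\delta v=h-\int h\,d\mu$ need not have a Lipschitz solution for bounded $h$. It does have one after a small correction of the right-hand side.

**Corollary 8.** *Let $h$ be measurable with $|h|\le1$, and let $0<\varepsilon<1$. There is a Lipschitz vector field $v$ such that, almost everywhere,*
$$\big(|\nabla v|^2+\kappa|v|^2\big)^{1/2}\le CK\log\frac e\varepsilon,\qquad\delta v\ge h-\int h\,d\mu-\varepsilon .$$
*Consequently $\|\delta v-h+\int h\,d\mu\|_{L^1(\mu)}\le2\varepsilon$.*

*Proof.* Let $\mathcal V=\{v\in C_c^\infty:|\nabla v|^2+\kappa|v|^2\le1\}$. For compactly supported $\nu$, put $\Sigma(\nu)=\sup_{v\in\mathcal V}\int\delta v\,d\nu$. By the Hahn–Banach theorem and Remark 7, Theorem 2 applies with $S_1=\Sigma(\nu)$. The tangent-line bound $x\log(e/x)\le y+x\log(1/y)$, with $y=c\varepsilon$, gives
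$$2d_{TV}(\nu,\mu)\le\varepsilon/2+T\,\Sigma(\nu),\qquad T=CK\log(e/\varepsilon).$$
This inequality is trivial when $K\Sigma(\nu)>1$.

For continuous $h$, apply the minimax theorem to $T\mathcal V$ and the probability measures on a closed ball. It yields $v\in T\mathcal V$ with $\delta v\ge h-\int h\,d\mu-\varepsilon$ on that ball. Now let the balls exhaust $\mathbb R^d$, and approximate a measurable $h$ in $L^1(\mu)$ by continuous functions bounded by $1$. A subsequence of the fields converges locally uniformly, and the inequality passes to the limit in distributions. The last claim follows from $\int\delta v\,d\mu=0$. ∎

### 6.2 The Malliavin–Stein bound and the fourth moment theorem

Let $\mathsf D$ and $\mathsf L$ be the Malliavin derivative and the Ornstein–Uhlenbeck generator on a Gaussian space [NP].

**Corollary 9.** *Let $X=(X_1,\dots,X_d)$ be centred, with $X_i\in\mathbb D^{1,2}$, and let $T_{ij}=\langle-\mathsf D\mathsf L^{-1}X_i,\mathsf DX_j\rangle$. Then*
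$$d_{TV}(X,\gamma)\le d_H(X,\gamma)\le C\big(\mathbb E|T-I|^2\big)^{1/2}.$$
*If each $X_i$ is a multiple Wiener integral, of any order, and $\operatorname{Cov}X=I$, then*
$$d_{TV}(X,\gamma)\le d_H(X,\gamma)\le C\sqrt{\mathbb E|X|^4-d(d+2)} .$$

*Proof.* By Malliavin integration by parts, $\mathbb E[T\mid X]$ is a Stein kernel. Apply (3) and Jensen's inequality. For multiple integrals with identity covariance, Nourdin and Rosiński [NR, proof of Theorem 4.3] showed that $\mathbb E|T-I|^2\le\mathbb E|X|^4-d(d+2)$. ∎

Unlike the results of [NPS, HMP], this bound allows both the dimension and the chaos orders to grow.

### 6.3 The central limit theorem

Let $X_1,X_2,\dots$ be i.i.d. and centred, with identity covariance. Assume that their law has Poincaré constant $P$, and put $W_n=n^{-1/2}\sum_{i\le n}X_i$.

**Corollary 10.** *For all $n\ge1$,*
$$d_H(W_n,\gamma)\le C\sqrt{\frac{(P-1)d}n},\qquad D(W_n)\le C\,\frac{Pd}n+Ce^{-cn/(Pd)}\,D(X_1).$$

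The first bound requires no density. The second gives $D(W_n)\lesssim Pd/n$ as soon as $n\ge CPd\log(2+D(X_1))$. The orders $\sqrt{d/n}$ and $d/n$ are attained for $n\ge d$ by products of centred exponential variables.

Previously, [CFP] gave $Pd/n$ times a logarithm involving $n$ and the Fisher information, and [DWX] gave $Pd/n$ times $D(X_1)$. Maitre [Ma] obtained $Cd/n$ for log-concave laws and noted that his method does not extend beyond them.

*Proof.* We recall the argument of [CFP]. For smooth Lipschitz $v$,
$$|\mathbb E\langle X_1,v(X_1)\rangle|\le\sqrt{Pd}\,\|\nabla v(X_1)\|_{L^2}.$$
The Riesz representation theorem gives a kernel with $\mathbb E|\tau|^2\le Pd$. Testing with linear $v$ gives $\mathbb E\tau=I$, so $\mathbb E|\tau-I|^2\le(P-1)d$. The vector $W_n$ has the kernel $\mathbb E[\frac1n\sum_i\tau(X_i)\mid W_n]$, whose squared discrepancy is at most $(P-1)d/n$. The first bound now follows from (3).

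Write $D_n=D(W_n)$ and assume $D_1<\infty$. We claim that if $u=Pd/m\le c_0$, with $c_0$ a small absolute constant, then for every $k\ge2$,
$$D_{km}\lesssim u\big(\log^2k+2^{-k}D_m\big).\tag{18}$$
All densities below are relative to $\gamma$. Put $\varphi(x)=x\log x-x+1$, and note that $\varphi(x)\le x\log x\lesssim\varphi(x)$ for $x\ge4$.

Let $g$ be the density of $W_m$. Write $g=(g\wedge4)+\epsilon h$, with $h$ a probability density; take $h=1$ if $\epsilon=0$. Then
$$\epsilon\le4\,d_H(W_m,\gamma)^2\lesssim u,\qquad\epsilon D(h)\le\int_{\{g>4\}}g\log g\,d\gamma+\epsilon\log\frac1\epsilon\lesssim D_m+1 .$$
Choose $c_0$ so that $\epsilon\le1/4$.

View $W_{km}$ as a normalized sum of $k$ copies of $W_m$, and let $f$ be its density. Let $f_1$ be the density obtained when one copy is replaced by a standard Gaussian vector. Let $f_2$ be the density obtained when all $k$ copies have density $h$. Expanding the product measure gives
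$$f\le4kf_1+\epsilon^kf_2 .$$
By data processing, $D(f_2)\le kD(h)$. By [LNP], the relative Fisher information along the Ornstein–Uhlenbeck flow is at most $S^2e^{-4t}/(1-e^{-2t})$. Apply this to $W_{(k-1)m}$, and integrate from the time at which $1-e^{-2t}=1/k$. This gives $D(f_1)\lesssim u(\log k)/k$.

At each point, one of three cases occurs.

* If $f\le64k$, then $\varphi(f)\lesssim(\log k)(\sqrt f-1)^2$.
* If $64k<f\le8kf_1$, then $f_1>8$ and $\varphi(f)\lesssim(k\log k)\,\varphi(f_1)$.
* If $64k<f\le2\epsilon^kf_2$, then $f_2\ge f$ and $\varphi(f)\lesssim\epsilon^k\varphi(f_2)$.

Integrating, and using the Hellinger bound for $W_{km}$, we get
$$D_{km}\lesssim u\log^2k+k\epsilon^{k-1}(D_m+1).$$
Since $k\epsilon^{k-1}\lesssim2^{-k}u$, this proves (18).

The sequence $D_n$ is nonincreasing [ABBN, Co]. Let $m=\lceil Pd/c_0\rceil$ and $k=\lfloor n/(4m)\rfloor$. If $k<2$, the assertion follows from $D_n\le D_1$. Otherwise, three applications of (18) give
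$$D_{km}\lesssim\log^2k+2^{-k}D_1,\qquad D_{2km}\lesssim\frac{1+D_{km}}k,\qquad D_{4km}\lesssim\frac{1+D_{2km}}k .$$
Hence $D_n\le D_{4km}\lesssim1/k+2^{-k}D_1$. Since $P\ge1$, we have $k\ge cn/(Pd)$, and the proof is complete. ∎

### 6.4 Invariant measures of diffusions

Suppose that $\int(\langle a,\nabla^2u\rangle+\langle w,\nabla u\rangle)\,d\nu=0$ for all $u\in C_c^\infty$, as for an invariant law of a diffusion with coefficients $a$ and $w$. If the integral below is finite, then $(a-I,\,w+\nabla V)$ is a weak Stein pair, and Theorem 1 gives
$$d_H(\nu,\mu)^2\le C\,C_P\int\big(\kappa|a-I|^2+|w+\nabla V|^2\big)\,d\nu .$$
The coefficients need only be measurable, and $a$ may be degenerate. Earlier stability estimates for perturbations of the diffusion matrix assume ellipticity and regularity [BRS], or concern transport distances [FM].
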